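\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\ba}{\mathbf a}
\newcommand{\bB}{\mathbf B}
\newcommand{\bY}{\mathbf Y}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{\bf Bi-orthogonal eigenvectors of polynomials in independent non-Gaussian random matrices: universality of the overlap matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

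\begin{abstract}
We study the left and right eigenvectors of a noncommutative polynomial in independent Wigner matrices, matrices with independent entries, and their adjoints. The entries may be real or complex and may be discrete; only two moments are prescribed. We assume that the polynomial is not composite and has no transposition symmetry. At every point of positive spectral density outside an algebraic curve, we prove that the nearby eigenvalues, together with their whole matrix of diagonal and off-diagonal overlaps, have the same limit as in the complex Ginibre ensemble. The polynomial enters only through two explicit scale factors. In particular, the heavy-tailed law of eigenvalue condition numbers found by Fyodorov and by Bourgade and Dubach holds throughout this class. The proof embeds the entries in martingales of constant conditional variance, and it identifies the limit as an infinite pencil built from the Bessel point process and a Gaussian matrix.
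\end{abstract}

\section{Introduction}

Let $\lambda_a$ be a simple eigenvalue of an $N\times N$ matrix, with right and left eigenvectors $\mathbf r_a$ and $\mathbf l_a^*$ normalized by $\mathbf l_a^*\mathbf r_a=1$. The spectral projector is $\Pi_a=\mathbf r_a\mathbf l_a^*$. The failure of the eigenvectors to be orthogonal is recorded by the overlap matrix
\begin{equation}
\mathcal O_{ab}=\Tr\Pi_a\Pi_b^*=(\mathbf l_a^*\mathbf l_b)(\mathbf r_b^*\mathbf r_a).
\end{equation}
A perturbation of norm one moves $\lambda_a$ with speed at most $\mathcal O_{aa}^{1/2}$. Under isotropic noise, $\mathcal O$ is proportional to the covariance matrix of the eigenvalue velocities.

Chalker and Mehlig \cite{CM} computed the mean overlaps in the complex Ginibre ensemble. Fyodorov \cite{F} and Bourgade and Dubach \cite{BD} then found the law of a diagonal entry: at a point $z$ of the unit disk, $\mathcal O_{aa}/(N(1-|z|^2))$ has the limiting density
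\begin{equation}\label{law}
s^{-3}e^{-1/s},\qquad s>0 .
\end{equation}
Extensions to several eigenvectors and to ensembles without Ginibre invariance are proposed in \cite{F}. For a single matrix with independent entries, bulk universality of the eigenvalues was proved in \cite{MO,DY}, and Osman \cite{O} proved universality of the law of a diagonal overlap. For the off-diagonal overlaps, Cipolloni, Erd\H os and Xu \cite{CEX} obtained optimal upper bounds and recorded universality as an open conjecture.

The non-normal matrices met in applications are usually assembled from several random pieces. Examples are products of transfer matrices, Jacobians of layered networks, and interaction matrices with symmetric and asymmetric parts. The natural class containing them consists of all noncommutative polynomials in independent random matrices. Much less is known there, even about eigenvalues. Convergence of the global eigenvalue distribution to the Brown measure was established only recently, by Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ} for Gaussian matrices and by Han \cite{Han} for entries with densities. Local statistics of products were obtained by Kopel, O'Rourke and Vu \cite{KOV} when four moments are Gaussian. For \emph{self-adjoint} polynomials in Wigner matrices, bulk universality is a recent theorem of Guionnet, Huang and Wang \cite{GHW}. Mean overlaps have been computed by diagrammatic and free-probability methods \cite{JNNPZ,BNST}.

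In this paper we determine the joint local law of the eigenvalues and all their overlaps for non-self-adjoint polynomials, with no smoothness assumption on the entries and no matching of higher moments.

Section 2 contains the results, the method and some open problems. Section 3 treats the deterministic equation that fixes the two scale factors. Section 4 contains the probabilistic argument.

\section{Discussion of the main results}

\subsection{The ensembles and the two scales}

Let $X_1,\dots,X_k$ be independent $N\times N$ matrices. Each is real, complex, real symmetric or complex Hermitian. The real and imaginary parts of the entries are independent up to the symmetry. They are centred and have the same variances as in the corresponding Gaussian ensemble (Ginibre, GOE or GUE, with off-diagonal variance $1/N$). All moments of the entries of $\sqrt N X_j$ are bounded uniformly.

Replace each non-Hermitian $X_j$ by the two Hermitian matrices $(X_j+X_j^*)/\sqrt2$ and $(X_j-X_j^*)/(i\sqrt2)$. This gives Hermitian matrices $y_1,\dots,y_g$ with
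\begin{equation}\label{cov}
\E\,(y_s)_{ij}(y_{s'})_{kl}=N^{-1}\delta_{ss'}(\delta_{il}\delta_{jk}+\epsilon_s\delta_{ik}\delta_{jl}).
\end{equation}
Here $\epsilon_s=0$ if $y_s$ comes from a complex matrix, and otherwise $\epsilon_s=\pm1$ and $y_s^T=\epsilon_sy_s$. A polynomial in the $X_j,X_j^*$ is a polynomial $P(y)$ with complex coefficients. We take it fixed and nonconstant. Its \emph{Brown measure} is that of $P$ evaluated at free semicircular variables.

We call $P$ \emph{composite} if $P=F(Q)$ with $F$ a one-variable polynomial of degree at least two. We call it \emph{symmetric} if it involves only real matrices and, for every tuple $y$ of complex square matrices, $P(y)$ and $P(\epsilon_1y_1^T,\dots,\epsilon_gy_g^T)$ have the same characteristic polynomial.

The scales are defined through a linearization, that is, a pencil
\begin{equation}\label{pencil}
L_z=a_0(z)\otimes1+\sum_{s=1}^g a_s\otimes y_s,\qquad a_0(z)=a_0(0)-z\,bc,\qquad (P-z)^{-1}=cL_z^{-1}b,
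\end{equation}
with $m\times m$ coefficients, a column $b$ and a row $c$. Put
\[
\ba_s=\begin{pmatrix}0&a_s\\a_s^*&0\end{pmatrix},\qquad
\bB=\begin{pmatrix}0&bc\\0&0\end{pmatrix},\qquad
J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
\cS(x)=\sum_{s\ge1}\ba_sx\ba_s .
\]
For $\eta>0$ the Dyson equation
\begin{equation}\label{dyson}
M^{-1}=\ba_0(z)-i\eta-\cS(M),\qquad \im M>0,
\end{equation}
has a unique solution $M(z,\eta)$ \cite{HRS}. We write $\tr$ for the trace of matrices of fixed size.

\begin{theorem}\label{T1}
Let $P$ be neither composite nor symmetric. There are a pencil \eqref{pencil}, with $\det L_z$ a constant multiple of $\det(P-z)$ for large $N$, and a proper real algebraic set $\mathcal C\subset\C$, with the following properties. On $\C\setminus\mathcal C$ the limit $M(z)=M(z,0+)$ exists and is real analytic, and the Brown measure has density $\rho(z)/\pi$, where
\[
\rho(z)=-\partial_{\bar z}\tr(M(z)\bB).
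\]
At each point of $\C\setminus\mathcal C$ where $\rho(z)>0$ we have $\im M(z)>0$, so that
\begin{equation}\label{sigma}
\sigma(z)=\frac{(c\,\im M_{22}\,c^*)\,(b^*\im M_{11}\,b)}{\rho(z)}
\end{equation}
is positive.
\end{theorem}

\subsection{Joint law of eigenvalues and overlaps}

We first describe the limit. Let $s_1<s_2<\cdots$ be the joint limit of the smallest singular values of $NZ$, where $Z$ is a complex Ginibre matrix with entries of variance $1/N$. This is the Bessel hard-edge process \cite{For}. Let $(\gamma_{ij})_{i,j\ge1}$ be standard complex Gaussians, independent of each other and of the $s_j$. Write $S_k=\diag(s_1,\dots,s_k)$ and $\gamma_k=(\gamma_{ij})_{i,j\le k}$. We shall see that
\begin{equation}\label{limit}
\xi(w)=\lim_{k\to\infty}\det(1-wS_k^{-1}\gamma_k),\qquad
\mathcal R(w)=\lim_{k\to\infty}(S_k-w\gamma_k)^{-1}
\end{equation}
exist, as a random entire function and a meromorphic function with Hilbert--Schmidt values. Let $w_1,w_2,\dots$ be the zeros of $\xi$ in order of increasing modulus. Let $\mathcal R_a$ be the residue of $\mathcal R$ at $w_a$, and set $\Omega_{ab}=\Tr\mathcal R_a\mathcal R_b^*$.

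\begin{theorem}\label{Theorem2}
Let $P$ be neither composite nor symmetric, and let $z\notin\mathcal C$ satisfy $\rho(z)>0$. Label the eigenvalues of $P(y)$ by increasing distance from $z$. For each fixed $n$, the first $n$ of them are simple with probability tending to one, and
\[
\left(\Big(\sqrt{N\rho(z)}\,(\lambda_a-z)\Big)_{a\le n},\ \Big(\frac{\mathcal O_{ab}}{N\sigma(z)}\Big)_{a,b\le n}\right)
\ \longrightarrow\ \big((w_a)_{a\le n},(\Omega_{ab})_{a,b\le n}\big)
\]
in distribution. The same limit is obtained for the complex Ginibre ensemble at $z=0$, with $\rho=\sigma=1$.
\end{theorem}

\begin{remark}
By the last sentence, the $w_a$ form the Ginibre determinantal process. By \cite{F,BD}, the pairs $(w_a,\Omega_{aa})$ have intensity $\pi^{-1}s^{-3}e^{-1/s}\,d^2w\,ds$. (Intensities pass to the limit because Ginibre eigenvalue counts have bounded second moments.) Thus \eqref{law} holds with $1-|z|^2$ replaced by $\sigma(z)$. The numerator in \eqref{sigma} has the product form predicted for the mean overlap in \cite{JNNPZ}. The choice $P=X_1$ covers the off-diagonal overlaps considered in \cite{CEX}, at microscopic distances and away from $\mathcal C$.
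\end{remark}

\begin{remark}
Every nonconstant polynomial equals $F(Q)$ for some non-composite $Q$. It has the eigenvectors of $Q$ and the eigenvalues $F(\lambda_a(Q))$, so excluding composite polynomials loses little. A polynomial that involves at least one complex matrix is never symmetric.
\end{remark}

\begin{remark}
Take $P=X_1\cdots X_k$ with non-Hermitian factors, for instance independent sign matrices. One can use the block-cyclic matrix of the $X_j$, shifted by $\omega=z^{1/k}$; a diagonal rescaling puts it in the form \eqref{pencil}. Its Dyson equation has the Ginibre solution, with $\im M=(1-|\omega|^2)^{1/2}$. The arguments of Sections 3.3 and 4 apply to this solution for $0<|z|<1$, with $z$ non-real if all factors are real. They give $\rho=|z|^{2/k-2}/k$ and $\sigma=k(1-|z|^{2/k})$, in agreement with the mean overlap in \cite{BNST}.
\end{remark}

\subsection{Discussion of the method and open problems}

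As in \cite{F}, the overlaps are read off from ratios of regularized characteristic polynomials. Here these ratios are compared between ensembles rather than computed. There are three steps.

First, we estimate products of resolvents by the method of characteristics, following the scheme of \cite{CEH}. Von Soosten and Warzel \cite{vSW} applied that method to entries with smooth densities by embedding them in diffusions. We use instead martingales with jumps whose conditional variance is exactly that of Brownian motion (normal martingales, see \cite{Em}). This covers discrete entries directly.

Second, we give the linearization a small Ginibre component. Moment matching \cite{EYY,TV} produces a Gaussian component, but one with the block structure of the pencil. The estimates of the first step allow us to exchange it for unstructured noise.

Third, we condition on all but the lowest singular values and vectors, in the spirit of the local equilibrium measures of \cite{BEY}. The remaining block is almost exactly unitarily invariant, which yields \eqref{limit}. A link between non-Hermitian and Hermitian local statistics has also been derived by replica methods in \cite{CXLR}.

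Non-compositeness is also the hypothesis of \cite{GHW}, and irreducible pencils play a related role in \cite{CKMYZ}.

We do not treat symmetric polynomials, for which the classes AI$^\dagger$ and AII$^\dagger$ of \cite{HKKU} are expected. Nor do we treat the spectral edge or points of $\mathcal C$. For real matrices with real coefficients, $\mathcal C$ contains the real axis, where the real-eigenvalue law of \cite{F} should appear.

\section{Proof of Theorem \ref{T1}}

\subsection{An irreducible linearization}

We may assume $P(0)=0$. We use three published facts.
\begin{enumerate}
\item If $P$ is not composite, then $P-z$ is irreducible in the free algebra for all but finitely many $z$ \cite[Theorem 3.2]{Vol}.
\item For $n\times n$ matrices $y_s$ and large $n$, the polynomial $\det(1-\sum A_s\otimes y_s)$ is irreducible if the $A_s$ generate the full matrix algebra. So is $\det f(y)$, if $f$ is irreducible and $f(0)\ne0$ \cite[Theorem 3.4, Lemma 4.2]{HKV}.
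\item Every realization $c(1-\sum A_sy_s)^{-1}b$ of a rational series is similar to a block triangular one that has a minimal realization as a diagonal block. In a minimal realization the vectors $A_wb$ span the space, where $w$ runs over all words, and so do the rows $cA_w$ \cite{BR}.
\end{enumerate}

Fix $z_*\ne0$ and a minimal realization $(P-z_*)^{-1}=cL_{z_*}^{-1}b$, of size $m$. Set $L_z=L_{z_*}-(z-z_*)bc$. Woodbury's formula gives \eqref{pencil}, and $\det a_0(z)=z/z_*$. Exchanging $z$ and $z_*$ shows that $a_0(z)^{-1}L_z$ is minimal for every $z\ne0$.

\begin{lemma}\label{irr}
If $z\neq0$ and $f=P-z$ is irreducible, then the matrices $A_s=-a_0(z)^{-1}a_s$ generate $M_m(\C)$.
\end{lemma}

\begin{proof}
Repeated Schur complements give a realization of $f^{-1}$ whose pencil has determinant $\det(f/f(0))$. Triangularize it. By Burnside's theorem and fact 2, exactly one diagonal block is nonzero and irreducible, and all others have zero coefficients. If the lemma fails, the minimal realization therefore has a zero block in its first or last position. By left-right symmetry we may assume $A_sv=0$ for all $s$ and some $v\ne0$.

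By minimality, $cv\ne0$ and $v$ is a combination of the vectors $A_wa_0^{-1}b$. So the nonzero constant $cv$ is a combination of the series obtained from $f^{-1}$ by deleting suffixes. Let $\partial_s$ delete a final letter $y_s$. Then
\[
\partial_s(f^{-1}q)=f^{-1}\big(\partial_sq-q(0)f(0)^{-1}\partial_sf\big).
\]
Hence $cv=f^{-1}q$ with $\deg q<\deg f$, which is impossible.
\end{proof}

The same triangular form shows that $\det L_z=z_*^{-N}\det(z-P)$. It also shows that, at free semicircular variables, the Fuglede--Kadison determinants of $L_z$ and $P-z$ agree up to a constant factor. Both identities are needed only for the $z$ in Lemma \ref{irr}, and the first extends to all $z$ by continuity.

Put into $\mathcal C$ the origin and the finitely many points at which $P-z$ is reducible. Add the points where the tuple $(a_sa_0^{-1})$ is similar to one of
\begin{equation}\label{tuples}
(a_s^*a_0^{*-1}),\qquad(\epsilon_s\bar a_s\bar a_0^{-1}),\qquad(\epsilon_sa_s^Ta_0^{-T}).
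\end{equation}
The last two cases cannot occur if $P$ involves a variable with $\epsilon_s=0$. In the first two cases, similarity gives $\det(1-P(y)/z)=\det(1-Q(y)/\bar z)$ for all $y$, with a fixed polynomial $Q$. The top homogeneous part of $P$ has a determinant that is not identically zero in large dimension, by Amitsur's theorem. Comparing these parts fixes $z/\bar z$, so $z$ lies on a line. The third case gives $\det(P(y)-z)=\det(P(\epsilon y^T)-z)$ for all $y$. This holds for finitely many $z$, since $P$ is not symmetric.

\subsection{The Dyson equation at $\eta=0$}

The solution $M=M(z,\eta)$ is the matrix-valued expectation of the resolvent of the Hermitization of $L_z$ at free semicircular variables. Hence $JMJ=-M^*$, and $\Gamma=\im M$ is block diagonal with $\tr\Gamma_{11}=\tr\Gamma_{22}$. All bounds below are locally uniform in $z\notin\mathcal C$ and uniform in $0<\eta\le1$.

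Let $T_s=\Gamma^{-1/2}M\ba_s\Gamma^{1/2}$ for $s\ge0$. The imaginary part of \eqref{dyson} reads $\Gamma=M(\eta+\cS(\Gamma))M^*$. It gives $\sum_{s\ge1}T_sT_s^*\le1$ and $\|\Gamma^{-1/2}M\|\le\eta^{-1/2}$. Since $\|\Gamma\|\le1/\eta$, the matrix
\[
T_0=1+\sum_{s\ge1}T_s^2+i\eta\,\Gamma^{-1/2}M\Gamma^{1/2}
\]
is bounded. Differentiating \eqref{dyson} gives
\[
\partial_\eta\big(\log|\det M|-\tfrac12\re\tr M\cS(M)\big)=-\tr\Gamma<0,
\]
and $\tr M\cS(M)=\sum_{s\ge1}\tr T_s^2$ is bounded. So $|\det M|$ is bounded below, and $T_0^{-1}$ is bounded. Therefore
\[
T_0^{-1}T_s=\Gamma^{-1/2}\diag(a_0^{*-1}a_s^*,\,a_0^{-1}a_s)\,\Gamma^{1/2}
\]
is bounded. By Lemma \ref{irr}, $\Gamma_{jj}^{-1/2}x\Gamma_{jj}^{1/2}$ is bounded for every matrix unit $x$. Thus both blocks of $\Gamma$ have bounded condition number. As their traces agree, so does $\Gamma$. It follows that $M=\Gamma^{1/2}T_0\Gamma^{-1/2}\ba_0^{-1}$ and its inverse are bounded.

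By uniqueness, $M(z,\eta)$ is semialgebraic. Being bounded, it has a semialgebraic limit $M(z)$. This limit is real analytic after we enlarge $\mathcal C$. The bound on the condition number shows that $\im M(z)$ is either zero or positive definite.

The $z$-derivative of the logarithm of the Fuglede--Kadison determinant of $L_z^*L_z+\eta^2$ is $-\tr M(z,\eta)\bB$, with the trace unnormalized on $M_m(\C)$. Letting $\eta\to0$ in the sense of distributions identifies the Brown density as $\rho/\pi$.

Suppose finally that $\im M(z)=0$, and put $Y=M_{21}$. Differentiating \eqref{dyson} shows that $x=\partial_{\bar z}Y$ and $x'=\partial_zY$ satisfy
\[
Y^{-1}xY^{-1}=\sum_{s\ge1} a_sxa_s,\qquad Y^{-1}x'Y^{-1}=bc+\sum_{s\ge1} a_sx'a_s .
\]
Pair the first equation with $x'$ and the second with $x$. This gives $\rho=-\tr(x\,bc)=0$, which completes the proof of Theorem \ref{T1}. \qed

\subsection{Stability}

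From now on fix $z\notin\mathcal C$ with $\rho=\rho(z)>0$. The matrix $\Sigma=\cS(\Gamma)=M^{-1}\Gamma M^{*-1}$ is positive and block diagonal. Replace $\ba_s$ and $\bB$ by $\Sigma^{-1/2}\ba_s\Sigma^{-1/2}$ and $\Sigma^{-1/2}\bB\Sigma^{-1/2}$, and $M$ by $\Sigma^{1/2}M\Sigma^{1/2}$. This leaves $\rho$ and $\sigma$ unchanged. We then have
\begin{equation}\label{norm}
\cS(M)=h+i,\qquad M=(\ba_0-h-i)^{-1},\qquad MM^*=M^*M=\Gamma,
\end{equation}
with $h$ Hermitian and block off-diagonal.

\begin{proposition}\label{stab}
The map $x\mapsto x-\cS(MxM^*)$ has kernel $\C1$ and range $\{x:\tr\Gamma x=0\}$. The map $x\mapsto x-\sum_s\epsilon_s\ba_sMx\bar M\bar\ba_s$ is invertible. If $x=\cS(M(\bB+x)M^*)$, then $\rho=\tr M(\bB+x)M^*\bB^*$.
\end{proposition}

\begin{proof}
Put $t_s=\ba_sM$ and $t_s'=\bar\ba_sM^T$. With sums over $s\ge1$, we have $\sum t_st_s^*=\sum t_s't_s'^*=1$ and $\sum t_s^*\Gamma t_s=\Gamma$. If $x=\sum\epsilon_st_sxt_s'^*$, expanding the squares gives
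\[
\sum\|\Gamma^{1/2}(t_sx-\epsilon_sxt_s')\|_F^2+\sum(1-\epsilon_s^2)\|\Gamma^{1/2}xt_s'\|_F^2=0 .
\]
Since $t_0=1+\sum t_s^2$, and likewise for $t_0'$, it follows that $t_0x=xt_0'$. Hence $\ba_s\ba_0^{-1}x=\epsilon_sx\,\bar\ba_s\bar\ba_0^{-1}$. By Schur's lemma, a nonzero block of $x$ would force one of the last two similarities in \eqref{tuples}. So $x=0$.

The same computation with $t'=t$ and $\epsilon_s=1$ shows that an element of the first kernel commutes with all $t_s$ and all $\ba_s\ba_0^{-1}$. It therefore lies in the span of $1$ and $J$. But $J$ does not commute with $t_s$, whose off-diagonal part is $i\ba_s\Gamma$. The range has codimension one and is annihilated by $\tr(\Gamma\,\cdot)$.

Finally, $\partial_zM=M(\bB+\cS(\partial_zM))M$. Using $M=-JM^*J$, one checks that $x=-\cS(\partial_zM)J$ solves the stated equation and that $\tr M(\bB+x)M^*\bB^*=-\partial_z\tr M\bB^*=\rho$. Adding a scalar to $x$ does not change this trace.
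\end{proof}

\section{Proof of Theorem \ref{Theorem2}}

We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le N^\varepsilon Y$ with probability at least $1-N^{-D}$, for all $\varepsilon,D>0$ and large $N$. The symbol $\lesssim$ allows factors $N^{o(1)}$.

\subsection{Products of resolvents}

We work on $\C^d\otimes\C^N$ with $d$ fixed. A matrix $x\otimes1$ is called \emph{constant} and is identified with $x$. The partial trace over $\C^N$, divided by $N$, is denoted by $\av{\cdot}$. Consider
\[
H=A+h+W,\qquad W=N^{-1/2}\sum_\alpha\xi_\alpha W_\alpha ,
\]
with $A$ and $h$ deterministic and Hermitian, and $h$ constant. The $\xi_\alpha$ are independent and real, with mean zero, variance one and uniformly bounded moments. Each $W_\alpha$ is Hermitian and supported on the $d\times d$ blocks $(x,y)$ and $(y,x)$, with boundedly many $\alpha$ for each pair. We assume
\begin{equation}\label{WYW}
\E\,WYW=\cS(Y)+N^{-1}\sum_rc_rY^Tc_r' .
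\end{equation}
Here the $c_r,c_r'$ are finitely many constant matrices, and $\cS(Y)=\sum\ba_s\av Y\ba_s$ for some constant Hermitian $\ba_s$. We also assume that $M=(A-i)^{-1}$ satisfies $\cS(M)=h+i$, and that $x_0=\cS(M(1+x_0)M)$ has a constant solution $x_0$. All these matrices have norm $\lesssim1$.

Write $M^+=M$ and $M^-=M^*$. Call a deterministic $B$ with $\|B\|\lesssim1$ \emph{regular} if, for all signs $\iota,\iota'$, the equation
\begin{equation}\label{reg}
x=\cS\big(M^\iota(B+x)M^{\iota'}\big)
\end{equation}
has a solution of norm $\lesssim1$. Then $B^*$ is regular as well. Put $G(\eta)=(H-i\eta)^{-1}$ and $D(\eta)=|G(\eta)|^{1/2}$.

\begin{proposition}\label{LL}
Fix $\varepsilon>0$. Let $N^{-1+\varepsilon}\le\eta,\eta'\le N^{-\varepsilon}$, write $G=G(\eta)$ and $D=D(\eta)$, and let $B$ be regular. Then
\begin{gather}
\|\av{G-M}\|\prec\eta+(N\eta)^{-1},\qquad\max_i\|De_i\|\prec1,\label{a}\\
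\|DBD\|_F\prec\sqrt N,\label{b}\\
N^{-1}\Tr G(\eta)BG(\eta')^*B^*=N^{-1}\Tr M(B+x)M^*B^*+O_\prec(N^{-\varepsilon/2}),\label{c}
\end{gather}
where $x$ solves \eqref{reg} with signs $+,-$. If $\eta\le N^{-1/2}$, then also
\begin{equation}\label{d}
\Tr(G-M)B\prec\sqrt N,\qquad\|DBD\|\prec\sqrt N\,(N\eta)^{-1/8}.
\end{equation}
For $\frac12\le t\le1$, the first bound in \eqref{a} also holds for the resolvent of $A+th+\sqrt t\,W$ at $i(\eta+1-t)$.
\end{proposition}

The proof rests on two lemmas.

\begin{lemma}\label{embed}
Let $\mu$ be a law on $[-\Lambda,\Lambda]$ with mean zero and variance one. There is a c\`adl\`ag martingale $\xi(t)$, $0\le t\le1$, with values in $[-\Lambda,\Lambda]$, such that $\xi(0)=0$, $\xi(1)$ has law $\mu$, and $\xi(t)^2-t$ is a martingale.
\end{lemma}

\begin{proof}
Let $\nu$ be a law of variance $v>v'\ge0$. For each $x$, let $\theta(x)\in[1-v'/v,1]$ be the smallest number for which $\nu_x=(1-\theta(x))\nu+\theta(x)\delta_x$ has variance $v'$. Choose $x$ with law proportional to $\nu(dx)/\theta(x)$. Then $\E\nu_x=\nu$.

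Start from $\mu$ and repeat this $n$ times, lowering the variance by $1/n$ each time. The process ends at a point mass whose position has law $\mu$. The successive means form a bounded martingale whose increments have conditional variance exactly $1/n$. Aldous' criterion gives tightness as $n\to\infty$, and any limit point has the required properties.
\end{proof}

We may assume $|\xi_\alpha|\lesssim1$. Indeed, condition $\xi_\alpha$ to be at most $N^{o(1)}$, and restore its mean and variance by mixing in a two-point law with superpolynomially small weight. This changes probabilities by less than any power of $N$.

Run independent martingales from Lemma \ref{embed}, one for each $\alpha$, and let $W_t$ be the resulting matrix. Their predictable brackets are continuous, so no two of them jump together. Put
\[
H_t=A+th+W_t,\qquad \ell=\eta+1-t,\qquad G_t(\eta)=(H_t-i\ell)^{-1},\qquad D_t=|G_t|^{1/2}.
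\]
Consider a chain $F_t=\Tr G_1B_1\cdots G_pB_p$. Here each $G_a$ is $G_t(\eta_a)$ or its adjoint, $M_a$ is correspondingly $M$ or $M^*$, and the $B_a(t)$ are deterministic. Indices are cyclic. Write $\ell_a=\eta_a+1-t$, $\ell=\min\ell_a$, $D_a=D_t(\eta_a)$, $\delta_a=\cS(G_a-M_a)$ and $Y_{ab}=G_aB_a\cdots G_b$.

\begin{lemma}\label{ito}
Let $\eta_a\ge1/N$ and $1\le\kappa\le N^{1/10}$. Suppose that before some stopping time
\[
\|G_a\|_F^2\le\kappa N/\ell_a,\qquad\|D_ae_i\|^2\le\kappa,\qquad\|D_aB_aD_{a+1}\|\le\Lambda_a ,
\]
where $\Lambda_a$ is deterministic, nondecreasing in $t$, and changes by a bounded factor when $\ell$ is halved. Put $e=(N\ell)^{-1/2}$ if at least one of the last bounds holds in Frobenius norm, and $e=1$ otherwise. Then, uniformly up to that time,
\begin{align*}
F_t-F_0={}&\int_0^t\Big[\sum_a\Tr(\cdots G_a\delta_aG_a\cdots)+N\sum_{a<b}\tr\av{Y_{ab}}\cS(Y_{ba})+\sum_a\Tr(\cdots\dot B_a\cdots)\Big]ds\\
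&+O_\prec(\kappa^Ce\,\Lambda_1\cdots\Lambda_p).
\end{align*}
\end{lemma}

\begin{proof}
Apply It\^o's formula and expand each jump in a Neumann series. The series converges because $|G_{ij}|\le\kappa$ and the jumps of $W_t$ are $\lesssim N^{-1/2}$. The second-order terms, including those from jumps, are given exactly by \eqref{WYW}. Their $\cS$-part, together with the explicit time dependence, is the displayed integrand. The compensator of the $k$th absolute powers of the jumps of $\xi_\alpha$ has rate at most $(N^{o(1)})^{k-2}$.

A term of order $k$ is $N^{-k/2}$ times a product of $k$ entries of sub-chains $Y=G_aB_a\cdots G_b$. Each $B_a$ occurs in exactly one of them. Divide each sub-chain by the corresponding $\Lambda_a$, and suppress powers of $\kappa$. Then $Y=D_aZD_b$ with $\|Z\|\le1$, so
\[
|Y_{ij}|\lesssim1,\qquad\|Y\|_F\lesssim\sqrt{N/\ell},\qquad \|Y\|_{\rm d}:=\Big(\sum_x\|Y_{xx}\|^2\Big)^{1/2}\lesssim\sqrt N .
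\]
If $Y$ contains a factor bounded in Frobenius norm, then $\|Y\|_F\lesssim1/\ell$ and $\|Y\|_{\rm d}\lesssim\|ZD_b\|_F\lesssim\ell^{-1/2}$. So, in every term, one sub-chain gains a factor $e$ in the last two bounds.

The transposed terms in \eqref{WYW} are bounded by $N^{-1}\|Y\|_F\|Y'\|_F\lesssim e/\ell$. In a third-order term with $x\ne y$, either all three entries lie in off-diagonal blocks, or they lie in the blocks $(x,x)$, $(y,y)$ and one off-diagonal block. The sums over $x,y$ are bounded by
\[
N^{-3/2}\|Y\|_F\|Y'\|_F\quad\text{and}\quad N^{-3/2}\|Y\|_{\rm d}\|Y'\|_{\rm d}\|Y''\|_F ,
\]
and both are $\lesssim e/\ell$. Terms with $x=y$, and terms of order $k\ge4$, sum to $\lesssim e$; for these it suffices to keep the distinguished sub-chain and bound the other entries by one.

In the same way, the bracket of the martingale part has rate $\lesssim N^{-1}\|Y\|_F^2+e^2\lesssim e^2/\ell$. Its jumps are $\lesssim N^{-1/2}\lesssim e$. Now use Freedman's inequality on each dyadic range of $\ell$.
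\end{proof}

\begin{proof}[Proof of Proposition \ref{LL}]
Take $0<\varepsilon'\ll\varepsilon$ and $\eta_*=N^{-1+\varepsilon}$. Let $\mathcal E$ consist of the numbers $2^k\eta_*\le N^{-\varepsilon'}$ together with $\eta,\eta'$. The functional calculus gives
\begin{equation}\label{dyad}
|G_t(\eta_*)|\le C\sum_{\eta\in\mathcal E}\im G_t(\eta)+CN^{\varepsilon'} .
\end{equation}
Let $\Gamma=\av{\im M}\ge(1+\|A\|^2)^{-1}$, and use the norm $|x|=\|\Gamma^{-1/2}x\Gamma^{-1/2}\|$. Since $\cS(\Gamma)=1$, we have $\|\cS(x)\|\le|x|$. If $|\av{G_a-M_a}|\le N^{-c}$, then Cauchy--Schwarz and $G_tG_t^*=\im G_t/\ell$ give
\begin{equation}\label{contr}
|\av{G_1\cS(x)G_2}|\le(1+N^{-c})\,|x|/\omega,\qquad\omega=\sqrt{\ell_1\ell_2}.
\end{equation}
Moreover $1/\omega\le-\dot\omega/\omega$. Gronwall's lemma therefore shows that, when $\omega_ta_t$ is nondecreasing,
\begin{equation}\label{gron}
|\Delta_t|\le a_t+(1+N^{-c})\int_0^t|\Delta_s|\frac{ds}{\omega_s}\quad\Longrightarrow\quad|\Delta_t|\le Ca_t\log N .
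\end{equation}

\emph{One resolvent.} Let $\cG_t=(H_t-i\ell-E_t)^{-1}$, where $E_t=i\eta x_0-t\,\cS(\cG_0-M)$. The equation for $x_0$ gives $\|E_t\|\lesssim\eta\ell$. So $\cG_t=D_tZD_t$ with $\|Z\|\le2$. Both Lemma \ref{ito} and \eqref{contr} apply to $\cG_t$, with $\delta$ replaced by $\cS(\Delta_t)$, where $\Delta_t=\av{\cG_t-\cG_0}$.

Stop when $|\Delta_t|\ge N^{-\varepsilon'}$ for some $\eta\in\mathcal E$, or when $\|D_t(\eta_*)e_i\|^2\ge N^{2\varepsilon'}$ for some $i$. Apply the lemma to $\Tr\cG_tx$ for constant $x$, with $\Lambda_1=1/\ell$. Then \eqref{gron} gives $|\Delta_t|\prec N^{C\varepsilon'}/(N\ell)$. The resolvent identity gives $|\av{G_t-\cG_t}|\lesssim\eta$.

Next apply the lemma with $B=e_ie_i^*$ and $\Lambda_1=N^{2\varepsilon'}$. Here $D_tBD_t$ has rank one, so the $\delta$-term is at most $\Lambda_1\|\delta\|/\ell$. We get $|(G_t)_{ii}|\prec N^{\varepsilon'}$, and \eqref{dyad} gives $\|D_t(\eta_*)e_i\|^2\prec N^{\varepsilon'}$. So with overwhelming probability we never stop. Since $\varepsilon'$ is arbitrary, we have for all $t$
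\begin{equation}\label{one}
|\av{G_t-M}|\prec\eta+(N\ell)^{-1},\qquad\|D_te_i\|\prec1 .
\end{equation}
This proves \eqref{a}. For the last assertion of the proposition, use the martingales $\sqrt t\,\xi_\alpha(s/t)$, $s\le t$.

\emph{Two resolvents.} Stop when $\|D_t(\eta_*)BD_t(\eta_*)\|_F^2\ge N\psi$, where $\psi=N^{3\varepsilon'}$. Take $\eta_1\le\eta_2$ in $\mathcal E$ and any signs; the other order is symmetric. Let $x$ solve \eqref{reg}. Put $B_t=B+(1-t)x$ and $\mathfrak m=\av{M_1B_0M_2}$, so that $\cS(\mathfrak m)=x$. Before the stopping time, $\|D_1B_tD_2\|_F\prec\sqrt{N\psi}$.

Let $\Delta_t=\av{G_1B_tG_2}-\mathfrak m$, so that $|\Delta_0|\lesssim\eta_2$. Apply Lemma \ref{ito} to $\Tr G_1B_tG_2x'$ for constant $x'$, with $\Lambda_1\prec\sqrt{N\psi}$ and $\Lambda_2=1/\omega$. The splitting term and the $\dot B$ term combine into the drift $\av{G_1\cS(\Delta_t)G_2}$. The $\delta_a$-term contributes $O_\prec(\sqrt\psi\,\|\delta_a\|\,\omega^{-1}\ell_a^{-1/2})$ to the drift of $\Delta_t$. By \eqref{gron} and \eqref{one},
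\[
|\Delta_t|\prec\frac{\sqrt\psi}{\omega}\Big(\eta_2+\frac1{N\sqrt{\ell_1}}\Big).
\]

Define $x'$, $B'_t$, $\mathfrak m'$ and $\Delta'_t$ in the same way for $B^*$, with $G_1$ and $G_2$ exchanged. For $N^{-1}\Tr G_1B_tG_2B_t'$, the splitting and $\dot B$ terms add up to $\tr\Delta_t\cS(\Delta_t')-\tr\mathfrak mx'$. The first part integrates to $O_\prec(\psi\eta_2+\psi(N\eta_1)^{-2})$. The $\delta_a$-terms are $O_\prec(\psi\|\delta_a\|/\ell_a)$. Hence
\begin{equation}\label{two}
\frac1N\Tr G_1B_tG_2B_t'=\frac1N\Tr M_1(B+x)M_2B^*+(1-t)\tr\mathfrak mx'+O_\prec\big(\psi\eta_2+\psi(N\eta_1)^{-1/2}\big).
\end{equation}
Replacing $B_t,B_t'$ by $B,B^*$ changes the left side by $O_\prec((1-t)/\omega)=O_\prec(1)$. Summing over signs and using \eqref{dyad}, we get $\|D_t(\eta_*)BD_t(\eta_*)\|_F^2\prec N^{1+2\varepsilon'}$. Again we never stop. This proves \eqref{b} at all times, and \eqref{two} at $t=1$ gives \eqref{c}.

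\emph{One and four observables.} For $\Tr G_tB$, the $\delta$-term is $O_\prec(N\|\delta\|\ell^{-1/2})$. Lemma \ref{ito} gives $\Tr(G-M)B\prec N\eta+\eta^{-1/2}$, which implies the first part of \eqref{d}.

Now take a chain with four factors $B$ or $B^*$ and parameters in $[\eta,\eta_+]$. A sub-chain with $q$ such factors satisfies $\|\av Y\|\prec\ell^{-1/2}$ if $q=1$, and $\|\av Y\|\prec N^{q/2}/(N\ell)$ if $q\ge2$. So the splitting terms are $O_\prec(N^2(N\ell)^{-1/2}/\ell)$. The $\delta_a$-terms are $O_\prec(N^2\|\delta_a\|/\ell_a)$, and $|F_0|\lesssim N$. Thus $F_1\prec N^2(\eta_++(N\eta)^{-1/2})$.

Choose $\eta_+=(N\eta)^{-1/2}$. For $\eta_1,\eta_2\in[\eta,\eta_+]$ we obtain
\[
\|(\im G(\eta_1))^{1/2}B(\im G(\eta_2))^{1/2}\|^4\le\Tr\big(\im G(\eta_1)B\im G(\eta_2)B^*\big)^2\prec N^2(N\eta)^{-1/2}.
\]
Sum this over the dyadic decomposition \eqref{dyad}, now cut at $\eta_+$. The terms involving the remainder $1/\eta_+$ are $\lesssim(\eta\eta_+)^{-1/2}=\sqrt N(N\eta)^{-1/4}$. This proves the second part of \eqref{d}.
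\end{proof}

\subsection{Inserting a Ginibre component}

We return to the normalized pencil \eqref{norm}. The Hermitization of $L=L_z$ is $A+h+W$, with $A=(\ba_0-h)\otimes1$ and $W=\sum\ba_s\otimes y_s$. Put
\[
p=\tr\Gamma_{11},\qquad\nu=Np,\qquad \zeta=w/\sqrt{N\rho},\qquad\bY(w)=\nu(L-\zeta\,bc),
\]
\[
\Phi(w,u)=\log\det\big(\bY(w)^*\bY(w)+u^2\big).
\]
A \emph{test function} is $F=\phi(\int\Phi\,d\mu_1,\dots,\int\Phi\,d\mu_r)$. Here $\phi$ is smooth with bounded derivatives, and the $\mu_j$ are signed measures of total mass zero with compact support in $\C\times(0,\infty)$.

Let $\tau$ be small. Define $\xi'_\alpha$ to be $\xi_\alpha$ with probability $1-\tau$, and a standardized two-point variable otherwise. Choose the latter so that $\E\xi_\alpha'^3=(1-\tau)^{-3/2}\E\xi_\alpha^3$; it is uniformly bounded. Let $W'$ and $W^G$ be the versions of $W$ built from the $\xi'_\alpha$ and from Gaussians. Let $W^f$ be the Hermitization of an $mN\times mN$ matrix $Z$ with independent complex Gaussian entries of variance $1/\nu$. All three are independent. The covariance of $W^f$ is $\cS^f(Y)=\nu^{-1}\diag(\Tr Y_{22},\Tr Y_{11})$, with no transposed part, and $\cS^f(M)=i$. For $0\le\theta\le\tau$ set
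\[
H^\theta=A+(1-\theta)h+\sqrt{1-\tau}\,W'+\sqrt{\tau-\theta}\,W^G+\sqrt\theta\,W^f .
\]
These are Hermitizations with the same $M$, and $H^\tau$ is the Hermitization of a matrix $L'+\sqrt\tau Z$.

For small $\theta$, the first two statements of Proposition \ref{stab} hold for the covariance $(1-\theta)\cS+\theta\cS^f$, with uniform bounds on the inverses. The identities $M=-JM^*J$ and $\cS(YJ)=-\cS(Y)J$ reduce \eqref{reg}, for all signs, to the case $+,-$. It follows that $x_0$ exists, because $\tr J\Gamma=0$. It also follows that a constant $B$ is regular whenever
\begin{equation}\label{orth}
\tr B\Gamma=\tr BJ\Gamma=0 .
\end{equation}
In particular $\bB$ is regular, and for $B=\bB$ the main term of \eqref{c} is $\rho+O(\theta)$.

Proposition \ref{LL} also applies to $H^\theta\oplus\overline{H^\theta}$. By the second statement of Proposition \ref{stab}, every constant matrix joining the two summands is regular. Hence
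\begin{equation}\label{DT}
\|DxD^T\|_F\prec\sqrt N\qquad\text{for every bounded constant }x .
\end{equation}

\begin{proposition}\label{compare}
There is a sequence $\tau=\tau_N\to0$, with $\tau=N^{-o(1)}$, such that the expectations of every test function for $L$ and for $L'+\sqrt\tau Z$ differ by $o(1)$.
\end{proposition}

\begin{proof}
Let $K=N^\varepsilon$, $\eta=K/N$ and $D=D(\eta)$. Write $\widetilde G(v)=(H-\zeta\bB-\bar\zeta\bB^*-iv)^{-1}$, where $H$ is any of the matrices under consideration. By \eqref{d}, $\widetilde G(\eta)=DZ_1D$ with $\|Z_1\|\le2$, uniformly for bounded $w$. Two applications of the resolvent identity then give
\begin{equation}\label{DZD}
\widetilde G:=\widetilde G(u/\nu)=DZ_2D,\qquad\|Z_2\|\prec K,
\end{equation}
uniformly for $(w,u)$ in a compact subset of $\C\times(0,\infty)$. For constant regular $B$, use
\[
\widetilde G-G(\eta)=G(\eta)\big(\zeta\bB+\bar\zeta\bB^*+i(u/\nu-\eta)\big)\widetilde G
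\]
together with \eqref{b} and \eqref{d}. This gives $\Tr(\widetilde G-M)B\prec K^{3/2}\sqrt N$. Since $\varepsilon$ is arbitrary, powers of $K$ can be absorbed in $\prec$.

Up to an additive constant, $\Phi=-\log|\det\widetilde G|$. By \eqref{DZD} and \eqref{a}, all entries of $\widetilde G$ are $O_\prec(1)$. So the $k$th derivative of $F$ in one variable $\xi_\alpha$ is $O_\prec(N^{-k/2})$. By a Neumann series, this remains true when that variable is moved towards zero. The variables of $H^0$ have the same first three moments as the $\xi_\alpha$, and their fourth moments differ by $O(\tau)$. Replacing them one at a time changes $\E F$ by $N^{o(1)}(\tau+N^{-1/2})$.

Next we differentiate $\E F(H^\theta)$ in $\theta$ and integrate by parts. The map $\cS-\cS^f$ is symmetric for the trace pairing, and it annihilates $\Gamma$ and $J\Gamma$. So it has the form $x\mapsto\sum b_r\tr(b_r'x)$ with $b_r,b_r'$ satisfying \eqref{orth}. Moreover $(\cS-\cS^f)(M)=h$. The first derivatives of $\phi$ therefore multiply integrals, against the $\mu_j$, of
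\begin{align*}
&-\Tr\widetilde Gh+\tfrac12\E_W\Tr\widetilde GW\widetilde GW-\tfrac12\E_{W^f}\Tr\widetilde GW^f\widetilde GW^f\\
&\qquad=\frac1{2N}\sum_r\Tr\big((\widetilde G-M)b_r\big)\Tr\big((\widetilde G-M)b_r'\big)+\frac1{2N}\sum_r\Tr\widetilde Gc_r\widetilde G^Tc_r'-\frac N2\tr Mh .
\end{align*}
Here $\widetilde G$ is held fixed in the two expectations. The last term drops out because $\mu_j$ has mass zero. The second derivatives of $\phi$ multiply integrals of
\[
\frac1N\sum_r\Tr\widetilde Gb_r\widetilde G'b_r'+\frac1N\sum_r\Tr\widetilde Gc_r\widetilde G'^Tc_r'^T,
\]
where $\widetilde G'$ corresponds to a second point $(w',u')$. All the remaining terms are $O_\prec(1)$, by \eqref{b}, \eqref{DT} and \eqref{DZD}. On exceptional events we use the trivial polynomial bounds.

The total error is thus $N^{o(1)}(\tau+N^{-1/2})$. The factor $N^{o(1)}$ is uniform in $\tau$ and, apart from a constant, depends on $F$ only through the supports of the $\mu_j$. A diagonal argument over compact sets gives $\tau_N$.
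\end{proof}

\subsection{The lowest singular values and vectors}

Fix this $\tau$, and let $K=\lfloor N^{1/10}\rfloor$. Write $\bY(0)=USV^*$, with singular values $s_j$ in increasing order. Then
\[
U^*\bY(w)V=S-w\mathsf g,\qquad \mathsf g=\nu(N\rho)^{-1/2}U^*(bc\otimes1)V .
\]
The subscripts $<$ and $>$ refer to the indices $j\le K$ and $j>K$. We first record estimates that hold with probability $1-o(1)$ in three cases: for $L$, for $L'+\sqrt\tau Z$, and for the Ginibre ensemble at the origin. In the last case $m=1$, $A=h=0$ and $bc=p=\rho=1$.

By \eqref{a}, $\sum_ju/(s_j^2+u^2)=1+o(1)$ uniformly for $N^\varepsilon\le u\le N^{1-\varepsilon}$. Apply the continuity theorem for Stieltjes transforms along an arbitrary sequence of scales. It gives
\begin{equation}\label{rig}
s_j=(1+o(1))\,\pi j/2\quad(K\le j\le K^4),\qquad\sum_{j>K^4}s_j^{-2}=O(K^{-4}).
\end{equation}
By \eqref{c}, for fixed $u,u'>0$,
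\[
\frac1{K^2}\sum_{i,j}|\mathsf g_{ij}|^2\frac{u}{(s_i/K)^2+u^2}\cdot\frac{u'}{(s_j/K)^2+u'^2}\longrightarrow1 .
\]
So the measures $K^{-2}\sum|\mathsf g_{ij}|^2\delta_{(s_i/K,s_j/K)}$ converge vaguely to $(2/\pi)^2$ times Lebesgue measure on $[0,\infty)^2$. Hence $\|\mathsf g_{<<}\|_F=(1+o(1))K$.

Put $d=(S^2+K^2)^{-1/2}$ and $X=d^{1/2}\mathsf gd^{1/2}$. By \eqref{b} and \eqref{d}, $\|X\|_F\prec1$ and $\|X\|\prec K^{-1/8}$. Therefore $S_>-w\mathsf g_{>>}$ is invertible for bounded $w$, with inverse $d_>^{1/2}O(1)d_>^{1/2}$. The Schur complement on the low indices is $Y(w)=S_<-C(w)$, where
\[
C(w)=w\mathsf g_{<<}+w^2\mathsf g_{<>}(S_>-w\mathsf g_{>>})^{-1}\mathsf g_{><} .
\]
Using $d_<^{-1}=O(K)$, $\|d\|\le1/K$ and $\|d\|_F=O(K^{-1/2})$, we get, locally uniformly in $w$,
\begin{gather}
\|\mathsf g_{<<}\|\prec K^{7/8},\qquad\|C(w)-w\mathsf g_{<<}\|_F\prec K^{7/8},\label{Cb}\\
\|\bY(w)^{-1}-V_<Y(w)^{-1}U_<^*\|_F\prec K^{-1/8}(1+\|Y(w)^{-1}\|_F).\label{schur}
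\end{gather}
On any fixed disk, $\det\bY(w)$ equals $\xi_N(w)=\det(1-S_<^{-1}C(w))$ times a function without zeros.

\begin{proposition}\label{gin}
The limits \eqref{limit} exist. For $L'+\sqrt\tau Z$, and for the Ginibre ensemble, the pair $(\xi_N,\xi_NY^{-1})$ converges in distribution to $(\xi,\xi\mathcal R)$, locally uniformly in $w$ and in Hilbert--Schmidt norm.
\end{proposition}

\begin{proof}
\emph{The matrix $L'$ is small on the low block.} Let $H'$ be the Hermitization of $L'$, and put $f(v)=\tau\nu^{-1}\Tr(L'L'^*+v^2)^{-1}$. The last assertion of Proposition \ref{LL}, with $t=1-\tau$, gives $f(\tau+N^{-1/2})=1+O_\prec(N^{-1/2})$. Since $\|L'\|\prec1$, we have $-vf'(v)/f(v)\ge N^{-o(1)}$ for $v\asymp\tau$. So $f(v_*)=1$ for some $v_*=(1+o(1))\tau$.

Condition on $L'$. The matrix $H^\tau/v_*$ then has the form of Section 4.1, with $A=H'/v_*$, $h=0$ and $\cS=\tau v_*^{-2}\cS^f$. All norms are $N^{o(1)}$. This $\cS$ maps even functions of $A$ to scalars and odd functions to zero. Also
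\[
1-\cS(M^2)=2\cS((\im M)^2)\ge2/(1+\|A\|^2).
\]
Hence $x_0$ exists and $A$ itself is regular, with scalar solutions of \eqref{reg}. Now \eqref{b}, at the scale $K/N$, gives
\begin{equation}\label{score}
\|U_<^*L'V_<\|_F\prec K/\sqrt N .
\end{equation}

\emph{The conditional law of the low block.} Given $L'$, the matrix $L=L'+\sqrt\tau Z$ has density proportional to $\exp(-\nu\|L-L'\|_F^2/\tau)$. In the variables $x_j=s_j^2$, Lebesgue measure is proportional to $\prod_{i<j}(x_j-x_i)^2\,dx\,dU\,dV$.

Take independent Haar matrices $\mathsf u,\mathsf v\in U(K)$, and put $U_0=U(\mathsf u\oplus1)$ and $V_0=V(\mathsf v^*\oplus1)$. Condition on $L'$, $U_0$, $V_0$ and $(s_j)_{j>K}$. Then $C(w)=\mathsf uC_0(w)\mathsf v$, where $C_0$ is fixed by the conditioning. The norms in \eqref{Cb} and \eqref{score} are fixed by it too. The Gaussian exponent depends on the remaining variables only through
\[
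-\frac{\|S_<\|_F^2}{\nu\tau}+\frac2\tau\re\Tr S_<U_<^*L'V_<=O_\prec\big(K^3/N+K^{5/2}/\sqrt N\big)=o(1).
\]
So, up to $o(1)$ in total variation, $\mathsf u$, $\mathsf v$ and $S_<$ are conditionally independent, with $\mathsf u,\mathsf v$ Haar distributed. Moreover $x_1,\dots,x_K$ have conditional density proportional to
\begin{equation}\label{dlr}
\mathbf 1_{x_1>0}\prod_{i\le K}\ \prod_{i<j\le K^4}(x_j-x_i)_+^2 .
\end{equation}
We have dropped the factors with $j>K^4$; by \eqref{rig} they change the density by a factor $1+O(1/K)$. For the Ginibre ensemble the same description holds directly, with $L'=0$ and $\tau=1$.

\emph{The singular values.} The function \eqref{dlr} is log-supermodular in all its variables. By the Holley inequality \cite[Theorem 2.2]{KR}, the law of $(x_i)_{i\le K}$ is stochastically increasing in $(x_j)_{K<j\le K^4}$. It is also covariant under scaling. By \eqref{rig}, these conditioning values in the two models agree up to factors $1+o(1)$. So, up to events of probability $o(1)$, the vector $(s_i)_{i\le K}$ lies stochastically between $1-o(1)$ and $1+o(1)$ times its Ginibre counterpart. In particular its first coordinates converge to the hard-edge process.

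For the Ginibre ensemble the $x_j$ have density proportional to $\prod_{i<j}(x_j-x_i)^2e^{-\sum x_j/N}$. Integration by parts with the vector field $x_j/(x_j+u^2)$ gives
\[
\E\Big(\sum_j\frac u{s_j^2+u^2}\Big)^2\le1 .
\]
Consequently, in both models and in the limit process, $\sum_js_j^{-2}$ is tight, and the tail $\vartheta_k=\sum_{k<j\le K}s_j^{-2}$ tends to zero in probability as $k\to\infty$, uniformly for large $N$. (In the limit process, $K=\infty$.)

\emph{Truncation.} Write $s_I=\prod_{i\in I}s_i$. Expanding the determinant and its cofactors gives
\[
\xi_N=\sum_I(-1)^{|I|}\frac{\det C_{I,I}}{s_I},\qquad
(\xi_NY^{-1})_{ji}=\sum_{I\ni i,j}\pm\frac{\det C_{I\setminus i,I\setminus j}}{s_I}.
\]
Under Haar $\mathsf u,\mathsf v$, distinct minors of $C$ are orthogonal. A minor of order $q$ has second moment
\[
\|\wedge^qC_0\|_F^2\binom Kq^{-2}\le\big(eq\|C_0\|_F^2/K^2\big)^q .
\]
Restricting to $I\subset\{1,\dots,k\}$ amounts to replacing $Y$ by its $k\times k$ corner. For $|w|\le R$, the conditional mean square error of this restriction is at most
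\[
\sum_{I\not\subset\{1,\dots,k\}}(C_R|I|)^{|I|}s_I^{-2}.
\]
Split $I$ into $q$ indices at most $k_0$ and $q'$ larger ones, where $k_0\le k$. We have $(C_R|I|)^{|I|}\le C_1^{q+q'}q!\,q'!$. The sum of $s_{I'}^{-2}$ over the possible larger parts $I'$ is at most $\vartheta_k\vartheta_{k_0}^{q'-1}/(q'-1)!$. Choose $k_0$ so that $C_1\vartheta_{k_0}\le\frac12$ with probability close to one. The error is then $\vartheta_k$ times a tight random variable. By Cauchy's formula it is small locally uniformly in $w$. The same estimate with $C=w\gamma$, whose minors have second moment $q!|w|^{2q}$, proves the existence of \eqref{limit}.

It remains to treat a fixed corner. By \eqref{Cb}, the corner of $C(w)-w\mathsf g_{<<}$ tends to zero. Let $c_a$ be the singular values of $\mathsf g_{<<}$. Realize the first $k$ rows of $\mathsf u$ and columns of $\mathsf v$ by orthonormalizing Gaussian vectors. The corner of $\mathsf g_{<<}$ is then, up to $o(1)$, distributed as $K^{-1}\sum_ac_a\mathbf z_a\mathbf z_a'^T$, with independent standard complex Gaussian vectors $\mathbf z_a,\mathbf z_a'\in\C^k$. Here $\sum c_a^2=(1+o(1))K^2$ and $\max c_a=o(K)$. By Lindeberg's theorem the corner converges to $\gamma_k$, independently of $S_<$.
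\end{proof}

Applied to the Ginibre ensemble, the proposition shows that the zeros of $\xi$ form the Ginibre process. Almost surely they are simple, have distinct moduli, and avoid any given point or circle.

\subsection{Removing the regularization}

Fix $R>0$. Put $f(w)=\det\bY(w)$ and
\[
\mathcal K(w,w')=\Tr\bY(w)^{-1}(\bY(w')^{-1})^*,\qquad\mathcal U(w)=\mathcal K(w,w).
\]
Since $e^{\Phi(w,1)}=\sum_q\|\wedge^q\bY(w)\|_F^2$, the function $\Phi(\cdot,1)$ is subharmonic, and
\[
|f|^2(1+\mathcal U)\le e^{\Phi(\cdot,1)}\le|f|^2e^{\mathcal U}.
\]
Let $2\re\chi$ be the harmonic function on $|w|<R$ with boundary values $\Phi(\cdot,1)$, where $\chi$ is holomorphic and $\chi(0)$ is real. Define
\[
\hat f=e^{-\chi}f,\qquad\Psi(w,w')=\hat f(w)\overline{\hat f(w')}\,\mathcal K(w,w').
\]
These functions are holomorphic in $w$ and $\bar w'$ and bounded by one. So they are tight in both models, and we pass to a subsequence along which both pairs converge in distribution.

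Consider first the model $L'+\sqrt\tau Z$. Write $f=\xi_Ne^{\chi'}$ on a larger disk. By Proposition \ref{gin} and \eqref{schur}, the function
\[
\Phi(\cdot,1)-2\re\chi'\le\log|\xi_N|^2+\mathcal U
\]
is bounded above in probability on the circle $|w|=R+1$. By the maximum principle the same holds inside. So $|\hat f(0)|$ is bounded below in probability. By Hurwitz's theorem, the limit of $\hat f$ has exactly the zeros of $\xi$. The limit of $\mathcal K$ is $\Tr\mathcal R(w)\mathcal R(w')^*$. In particular $\mathcal U(w)$ is tight at each fixed $w$.

We now transfer this to $L$. Proposition \ref{compare} applies to finitely many of the variables $\Phi(w,u)-2\re\chi(w)$, since $2\re\chi$ is a Poisson integral of $\Phi(\cdot,1)$. Let $\Theta=\Phi(w,2u)-\Phi(w,u)$. We always have $\Theta\le3u^2\mathcal U(w)$. Conversely, $\Theta\le\frac12$ forces all singular values of $\bY(w)$ to exceed $u$, and then $\mathcal U(w)\le C/u^2$. So $\mathcal U(w)$ is tight for $L$ too. Furthermore
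\[
\log|\hat f(w)|^2=\Phi(w,u)-2\re\chi(w)+O(u^2\mathcal U),\qquad\mathcal U(w)=\frac{\Theta}{3u^2}+O(u^2\mathcal U^2).
\]
Let $N\to\infty$ and then $u\to0$. The limits of $(|\hat f|^2,\mathcal U)$ in the two models have the same finite-dimensional distributions. These data determine the zeros of $\hat f$ with their multiplicities. They also determine $\mathcal K$, because a function holomorphic in $w$ and $\bar w'$ is determined by its diagonal.

So for $L$ as well, the zeros of $f$ converge to the $w_a$, jointly with the convergence of $\mathcal K$ to $\Tr\mathcal R(w)\mathcal R(w')^*$ away from them. These zeros are the points $\sqrt{N\rho}\,(\lambda_a-z)$, and they are simple with probability tending to one.

It remains to restore the vectors $b$ and $c$. Put $p_1=b^*\Gamma_{11}b$ and $p_2=c\,\Gamma_{22}c^*$. The matrices $\diag(bb^*-p_1/p,0)$ and $\diag(0,c^*c-p_2/p)$ satisfy \eqref{orth}. By \eqref{b},
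\[
\|U_<^*bb^*U_<-p_1/p\|+\|V_<^*c^*cV_<-p_2/p\|\prec K/\sqrt N .
\]
Together with \eqref{schur}, this gives
\[
\Tr\big(c\bY(w)^{-1}b\big)\big(c\bY(w')^{-1}b\big)^*=\frac{p_1p_2}{p^2}\,\mathcal K(w,w')+o(1)
\]
uniformly on contours that avoid the limiting zeros. By \eqref{pencil}, $\nu\,c\bY(w)^{-1}b=(P-z-\zeta)^{-1}$. Its residue in $w$ at the $a$th zero is $-\sqrt{N\rho}\,\Pi_a$. Taking residues in $w$ and $\bar w'$ therefore yields
\[
\mathcal O_{ab}=\frac{\nu^2}{N\rho}\cdot\frac{p_1p_2}{p^2}\,(\Omega_{ab}+o(1))=N\sigma(z)\,(\Omega_{ab}+o(1)),
\]
in the sense of joint convergence in distribution with the eigenvalues. The subsequence and $R$ were arbitrary. For the Ginibre ensemble the conclusion follows directly from Proposition \ref{gin} and \eqref{schur}. This proves Theorem \ref{Theorem2}. \qed

\end{document}
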